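# Space-time chaos in the cubic complex Ginzburg–Landau equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard cubic complex Ginzburg–Landau equation on the line, with no forcing and no added terms, has positive topological entropy per unit length for an open set of parameters. On a long circle its topological entropy grows at least linearly with the length. The main obstacle is the instability of the zero state. We overcome it with a lattice of pulses that opens a spectral gap by Bragg reflection and keeps itself tuned while moving chaotically. The proof uses no numerics.

## 1. Introduction

The equation
$$A_t=(1+i\alpha)A_{xx}+A-(1+i\beta)|A|^2A,\qquad x\in\mathbb R,\tag{1}$$
is a standard model of space-time chaos. Restrict its bounded solutions on $\mathbb R^2$ to $[0,T]\times[0,\ell]$, and let $N_\epsilon(T,\ell)$ be the number of $\epsilon$-balls in $L^\infty$ needed to cover these restrictions. The *space-time entropy*, or topological entropy per unit length, is
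$$h(\alpha,\beta)=\lim_{\epsilon\to0}\ \limsup_{T,\ell\to\infty}\frac{\log N_\epsilon(T,\ell)}{T\ell}.$$

**Previous results.** Collet and Eckmann [CE2] introduced this entropy, with (1) as their main example, and proved that it is finite. Their lower bounds in [CE1] measure spatial complexity only. Ruelle [Ru] had earlier proposed that chaos in large systems is extensive.

Positive space-time entropy is known for coupled map lattices (Bunimovich and Sinai [BS]) and for PDEs with specially designed space-time periodic forcing (Mielke and Zelik [MZ1, MZ2]). The best result for Ginzburg–Landau equations is due to Turaev and Zelik [TZ]. They treat a cubic–quintic equation in which the zero state is *stable* and the phase symmetry is *broken* by a constant force. Their proof needs both features, and (1) has neither.

On a fixed periodic domain, temporal chaos has been obtained for the Ginzburg–Landau equation with an added large third-order dispersion [OTZ]. There are also computer-assisted proofs for the Kuramoto–Sivashinsky equation [WZ] and the forced Navier–Stokes equations [Ca]. These results give no entropy per unit length. To my knowledge, $h(\alpha,\beta)>0$ was not known for any $(\alpha,\beta)$.

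**Theorem.** *For every $\varepsilon>0$ there is $\beta_0$ such that the region*
$$\mathcal P=\{\alpha\beta<0,\ |\beta|>\beta_0,\ |\alpha|>|\beta|^{1+\varepsilon}\}$$
*contains an open subset of full Lebesgue measure on which the following hold.*

**(a)** *There are $T_0,L_0>0$ and closed sets $K_0,K_1\subset C([0,L_0])$, at positive distance from each other, with this property. For every $\omega\in\{0,1\}^{\mathbb Z^2}$, equation (1) has a solution on $\mathbb R^2$, bounded uniformly in $\omega$, such that*
$$|A(jT_0,\,nL_0+\cdot\,)|\in K_{\omega(j,n)}\quad\text{for all }(j,n)\in\mathbb Z^2.$$
*In particular, $h(\alpha,\beta)\ge \log 2/(T_0L_0)>0$.*

**(b)** *There is $c>0$ such that, for all large $\ell$, the topological entropy of (1) on $\mathbb R/\ell\mathbb Z$ is at least $c\ell$.*

Part (a) gives a count in every large window, so the order of the limits in the definition of $h$ does not matter. The theorem concerns topological entropy. It makes no claim about typical initial data or about parameters outside $\mathcal P$.

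**Method.** Equation (1) has explicit pulses, but their essential spectrum crosses the imaginary axis. The centre manifold theory of [MZ2], on which [TZ] rests, therefore does not apply. The proof has three parts.

1. A pulse weakly reflects the neutral waves of the zero state. A lattice of four-pulse clusters, tuned to a Bragg resonance, removes the neutral spectrum. The gap survives if a sparse set of clusters is completely out of tune (§§2–3). This permits a reduction to a lattice of ODEs (§4).
2. A pair of pulses has a grid of heteroclinic orbits. Two pairs with different frequencies force each other, so either can be led along any directed path in its grid (§5).
3. The clusters take turns. On its turn a cluster can write a bit, and it then walks back into tune (§6).

The idea of arresting the drift of pulses by choosing their itineraries comes from [TZ].

## 2. One pulse

### Normal form

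Complex conjugation changes the signs of both parameters, so assume $\alpha>0>\beta$. Define $\mu>0$ by
$$\arctan\mu+\arctan(\mu/2)=\arctan(1/\alpha)+\arctan(1/|\beta|),$$
and put
$$B=1/\alpha,\quad D=B+i,\quad \lambda=1+i\mu,\quad \Lambda=\lambda(\lambda+1),\quad k_0^2=-\frac{\operatorname{Re}(D\lambda^2)}B=\frac{2\mu}B-1+\mu^2 .$$
Then $-D\Lambda$ is a positive multiple of $1+i\beta$. A substitution $A=C_1e^{iC_2t}u\big(t/(Bk_0^2),x/k_0\big)$ with real $C_1,C_2$ turns (1) into
$$u_t=D\,(u_{xx}-\lambda^2u+\Lambda|u|^2u).\tag2$$
We use $(\mu,k_0)$ as coordinates on the parameter region. There $\mu\asymp1/|\beta|$ and $k_0^2\asymp\alpha/|\beta|$. Hence, uniformly on $\mathcal P$ as $\beta_0\to\infty$,
$$\mu\to0,\qquad k_0\to\infty,\qquad k_0^{-C(\varepsilon)}\le B\le\mu .\tag3$$
We always assume that $\beta_0$ is large.

In this section $S=\operatorname{sech}x$ and $T=\tanh x$. Equation (2) has the stationary pulse $U=S^\lambda$ of Hocking and Stewartson [HS]. Its linearization is $\mathcal L=D\mathcal L_0$, where
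$$\mathcal L_0v=v''-\lambda^2v+\mathcal Vv,\qquad \mathcal Vv=\Lambda(2|U|^2v+U^2\bar v).$$
We complexify by treating the components of $V=(v,\bar v)$ as independent. Then $\mathcal V$ is a matrix potential, and $\mathcal LV=zV$ reads
$$V''-\operatorname{diag}(q_1^2,q_2^2)V+\mathcal VV=0,\qquad q_1^2=\lambda^2+z/D,\quad q_2^2=\bar\lambda^2+z/\bar D.\tag4$$
The essential spectrum consists of the ray $z=-D(k^2+\lambda^2)$, $k\in\mathbb R$, and its conjugate. The ray crosses the imaginary axis at $k=\pm k_0$. Call the crossing point $-i\nu$.

For $B=\mu=0$, equation (2) is the nonlinear Schrödinger equation and $q_1^2+q_2^2=2$. Substitution shows that (4) then has Kaup's solutions [Ka]
$$Y_q=e^{qx}\big((q-T)^2,\,-S^2\big),\qquad q=\pm q_1,\tag5$$
and the same expressions with the components exchanged and $q=\pm q_2$.

### Zero modes

Put $\varphi_1=-U'$ and $\varphi_2=iU$. Adjoints are taken with respect to the pairing $\operatorname{Re}\int\psi v$.

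**Lemma 1.** *The kernel of $\mathcal L_0$ is spanned by $\varphi_1,\varphi_2$. The adjoint kernel is spanned by an odd function $\psi_1$ and an even function $\psi_2$, with $\psi_i\sim c_ie^{-\lambda x}$ as $x\to+\infty$ and $c_i\ne0$. The numbers $N_i=\operatorname{Re}\int D^{-1}\psi_i\varphi_i$ are nonzero, and*
$$\zeta=\zeta_1+i\zeta_2:=\frac{c_2N_1}{c_1N_2}=\frac{\zeta^0(\mu)}{k_0^2},\qquad \operatorname{Re}\zeta^0=\mu+O(\mu^2),\quad \operatorname{Im}\zeta^0=\tfrac13+O(\mu).$$
*In particular $\zeta_1,\zeta_2>0$.*

*Proof.* At $\mu=0$ the operator $\mathcal L_0$ acts on real and imaginary parts as $L_+=\partial^2-1+6S^2$ and $L_-=\partial^2-1+2S^2$. Their kernels are spanned by $ST$ and $S$. So for small $\mu$ the kernel and the adjoint kernel are one-dimensional in each parity class, and they depend analytically on $\mu$.

With $\psi=S^{-i\mu}\chi$, the adjoint equation becomes
$$\chi''-\chi+4S^2\chi+2S^2\bar\chi+i\mu\,(2T\chi'-2\chi+7S^2\chi-3S^2\bar\chi)=O(\mu^2).$$
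Use $L_-(xS)=-2ST$, $L_-(ST)=-4S^3T$, $L_+S=4S^3$ and $L_+(S+xS')=2S$. With a suitable real normalization we get
$$\psi_1=S^{1-i\mu}\big[T+2i\mu(T-x)\big]+O(\mu^2),\qquad \psi_2=S^{1-i\mu}\big[i+\mu(1+2xT)\big]+O(\mu^2).$$
Since $\mathcal V=O(S^2)$, the function $e^{\lambda x}\psi_i$ converges as $x\to\infty$, together with its $\mu$-derivatives. Thus, up to $O(\mu^2)$,
$$c_1=2\big(1+i\mu(2-\log2)\big),\qquad c_2=2i\big(1-i\mu(1+\log2)\big),\qquad c_2/c_1=i+3\mu .$$
(Compare [TZ, §3].)

Put $I_i=\int\psi_i\varphi_i$. The identities
$$\mathcal L_0(ixU)=2iU',\qquad \mathcal L_0(U+xU')=2\lambda^2U\tag6$$
show that $I_1$ and $\lambda^2I_2$ are real. They depend only on $\mu$, and they equal $\frac23+O(\mu)$ and $-2+O(\mu)$. Finally,
$$N_1=\frac{B\,I_1}{|D|^2},\qquad N_2=-\frac{Bk_0^2\,\lambda^2I_2}{|D|^2|\lambda|^4}.\qquad\square$$

Define $\kappa_i(v)=N_i^{-1}\operatorname{Re}\int D^{-1}\psi_iv$ and $\Pi v=\kappa_1(v)\varphi_1+\kappa_2(v)\varphi_2$. Then $\Pi^2=\Pi$ and $\Pi\mathcal L=\mathcal L\Pi=0$.

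**Lemma 2.** *The operator $\mathcal L-\Pi-z:H^2\to L^2$ is invertible for $z\in i\mathbb R\setminus\{\pm i\nu\}$.*

*Proof.* It is Fredholm of index zero, and any $V$ in its kernel has $\Pi V=0$. So it suffices to exclude eigenvalues of $\mathcal L$ in $i\mathbb R\setminus\{0,\pm i\nu\}$. Inverting the constant part of (4) gives $\|V\|_\infty\le C\|V\|_\infty/\min|q_i|$. Hence such eigenvalues lie in a fixed bounded set.

The Evans function is the Wronskian of the four solutions of (4) that behave like $e^{\pm q_ix}e_i$ at $\mp\infty$. For $\operatorname{Re}q_i>0$ its zeros are the eigenvalues, counted with algebraic multiplicity. By the gap lemma [GZ, KS], it is analytic in $(q_1,q_2,\mu)$ on a neighbourhood of $\{\operatorname{Re}q_i\ge0\}$. For $B=\mu=0$, formula (5) shows that it equals
$$\pm4q_1q_2\Big(\frac{q_1-1}{q_1+1}\Big)^2\Big(\frac{q_2-1}{q_2+1}\Big)^2 .$$
So an imaginary eigenvalue must have $z$, $q_1$ or $q_2$ small.

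The zero at $q_1=0$ is simple. An eigenvalue with $q_1$ small therefore has $q_1=O(\mu)$, and $\operatorname{Re}z=Bk_0^2+O(\mu^2)$. This is positive, because $Bk_0^2\ge\mu$. The case of small $q_2$ is conjugate to this one.

For $B=\mu=0$ the eigenvalue $z=0$ has multiplicity four, and by (6) it has multiplicity two in each parity class. After perturbation one eigenvalue in each class is still $0$. The other is real, since $\mathcal L$ is a real operator. $\square$

### Scattering

Let $z=-D(k^2+\lambda^2)$, with $|\operatorname{Re}k|$ large and $|\operatorname{Im}k|\le\frac14$. Then $\operatorname{Re}q_2\ge|k|/2$. Put
$$G(x)=\operatorname{diag}\Big(\frac{e^{ik|x|}}{2ik},\,-\frac{e^{-q_2|x|}}{2q_2}\Big).$$
The operator $V\mapsto G*(\mathcal VV)$ has norm $O(1/|k|)$ in the norm $\sup e^{-|x|/2}|V|$. So the equations $V^\pm=e^{\pm ikx}e_1-G*(\mathcal VV^\pm)$ have unique solutions. These are analytic in $(k,\mu,B)$, and $V^-(x)=V^+(-x)$. The transmission and reflection coefficients are
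$$\mathfrak t(k)=1-\frac1{2ik}\int e^{-ikx}(\mathcal VV^+)_1,\qquad \mathfrak r(k)=-\frac1{2ik}\int e^{ikx}(\mathcal VV^+)_1 .$$
Replacing $U$ by $e^{i\phi}U$ conjugates $\mathcal V$ by $\operatorname{diag}(1,e^{-2i\phi})$. This does not change $\mathfrak t$ or $\mathfrak r$.

**Lemma 3.** *Let $k=\pm k_0$. Uniformly for small $\mu$ and large $k_0$,*
$$\log|\mathfrak t|=-6\mu/k+O(\mu/k^2),\qquad \mathfrak r=O(|k|^{-n})\ \text{ for every }n .$$
*Moreover $\mathfrak r\ne0$ for almost every $(\mu,k_0)$.*

*Proof.* Here $B=2\mu/(k^2+1-\mu^2)$. The Neumann series gives $\log\mathfrak t=2i\Lambda/k+O(k^{-2})$, uniformly for $\mu$ in a small complex disc. At $\mu=0$ we have $V^+=Y_{ik}/(1+ik)^2$, so $|\mathfrak t|=1$ and $\mathfrak r=0$. Since $\operatorname{Im}\Lambda=3\mu$ for real $\mu$, Cauchy's estimate gives the first claim.

For the second claim, look for a formal solution $e^{ikx}\sum k^{-n}V_n$ with $V_n=(v_n,w_n)$. Treat $b=1+q_2^2/k^2\approx2$ as a parameter. Take $v_0=1$, $w_0=w_1=0$, and
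$$2iv_{n+1}'=-v_n''-(\mathcal VV_n)_1,\quad v_{n+1}(-\infty)=0,\qquad b\,w_{n+2}=2iw_{n+1}'+w_n''+(\mathcal VV_n)_2 .$$
By induction, $v_n'$ and $w_n$ decay exponentially with all their derivatives. A long truncation of the series solves (4) up to $O(|k|^{-n})$ in $L^1$. It has the same incoming wave as $V^+$ and no reflected wave. By the integral equation it differs from $V^+$ by $O(|k|^{-n})$ in $L^\infty$. Hence $\mathfrak r=O(|k|^{-n})$.

For the last claim it suffices, by analyticity, to show that $\partial_\mu\mathfrak r\ne0$ at $\mu=0$. To first order, $q_2^2=k^2+2-4i\mu$. The diagonal entries of $\mathcal V$ change by $\pm6i\mu S^2$, and the off-diagonal change is antisymmetric. The unperturbed operator is symmetric for the bilinear pairing. Pair (4) with $Y_{ik}$ and integrate by parts. The boundary term is $2ik(1+ik)^2\mathfrak r$, so
$$2k(1+ik)^4\,\partial_\mu\mathfrak r=-\int e^{2ikx}\big[6S^2(ik-T)^4-6S^6+4S^4\big]dx=\frac{4\pi k\,(1+k^2)(3k^2-1)}{3\sinh\pi k}\ne0 .$$
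To evaluate the integral, put $E_n=\int e^{2ikx}S^2T^n$ and use $E_0=2\pi k/\sinh\pi k$ and $(n+2)E_{n+1}=2ikE_n+nE_{n-1}$. $\square$

## 3. The Bragg gap

Fix parameters with $\mathfrak r(-k_0)\ne0$. Write $\mathfrak t(-k_0)=e^{i\vartheta}$ with $\vartheta$ small, and put
$$\gamma=-\tfrac12\operatorname{Im}\vartheta,\qquad r_0=\mathfrak r(-k_0)/\mathfrak t(-k_0),\qquad r=|r_0|,\qquad N=\lceil1/r\rceil .$$
By (3) and Lemma 3, $\gamma\sim3\mu/k_0>0$, and
$$r/(B\gamma^2)\ \text{ is as small as we please if $\beta_0$ is large.}\tag7$$
As $w$ runs through a period of the line $\operatorname{Im}w=-\gamma$, the value $\cos w\cos2w$ winds around $0$. So we can choose $w_0$ on this line with
$$4r_0\cos w_0\cos2w_0=im_0,\qquad m_0>0.\tag8$$
Then $r\gamma^2\le m_0\le5r$.

Let $\|\cdot\|_\pi$ denote distance to $\pi\mathbb Z$. We consider large $R$ and $L$ with
$$\|k_0R\|_\pi\le r,\qquad \|k_0L-4\operatorname{Re}\vartheta-8\gamma/B\|_\pi\le r^2,\qquad |L-8R|\le1.\tag9$$
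For each such $R$ the allowed values of $L$ contain an interval.

A *configuration* is a sequence $\mathbf m=(y_j,\phi_j)_{j\in\mathbb Z}\in\ell^\infty$. Its pulses are $U_j=e^{i\phi_j}U(x-\xi_j)$, where
$$\xi_{4n+l}=nL+lR+y_{4n+l},\qquad l=1,\dots,4 .$$
The four pulses with a given $n$ form *cluster $n$*. This cluster is *tuned* if
$$\|k_0y_{4n+l}-\theta_l\|_\pi\le r\quad(l=1,\dots,4),\qquad \theta_l:=l(\operatorname{Re}\vartheta+\gamma/B)-(l-\tfrac52)\operatorname{Re}w_0 .$$

Fix $Y\ge1$. Let $\mathfrak M$ be the set of configurations in which all $|y_j|\le Y$ and all clusters outside some residue class mod $N$ are tuned. Let $\mathfrak M'$ be the open $r/k_0$-neighbourhood of $\mathfrak M$. In §§3–4, constants may depend on the parameters and on $Y$, but not on $R$, $L$, $\mathbf m$ or $z$.

Let $\mathcal V_j$, $\Pi_j$ and $\kappa_j=(\kappa_{j,1},\kappa_{j,2})$ be the objects of §2, translated and rotated to the pulse $U_j$. Put $\ell_j=\xi_{j+1}-\xi_j$ and
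$$\mathcal A_{\mathbf m}=D\Big(\partial_x^2-\lambda^2+\sum_j\mathcal V_j\Big)-\sum_j\Pi_j .$$

**Proposition 4.** *For large $R$, all $\mathbf m\in\mathfrak M'$ and all $z\in i\mathbb R$, the operator $\mathcal A_{\mathbf m}-z$ is invertible, and*
$$\|V\|_{H^2}+|z|\,\|V\|_{L^2}\le CR\,\|(\mathcal A_{\mathbf m}-z)V\|_{L^2}.\tag{10}$$

We first treat the equations for the wave amplitudes.

**Lemma 5.** *There is $\epsilon_1>0$ such that the following holds for large $R$ and $\mathbf m\in\mathfrak M'$. Let $z=-D(k^2+\lambda^2)\in i\mathbb R$, with $|z+i\nu|\le\epsilon_1$ and $\operatorname{Im}k>0$. If $\ell^2$ sequences satisfy*
$$a_{j+1}=e^{ik\ell_j}(\mathfrak ta_j+\mathfrak rb_j)+f_j,\qquad b_j=e^{ik\ell_j}(\mathfrak ra_{j+1}+\mathfrak tb_{j+1})+f_j',\tag{11}$$
*then $\|(a,b)\|\le C\|(f,f')\|$.*

*Proof.* The number $k$ is close to $k_0$ or to $-k_0$. Near $k_0$, Lemma 3 gives $|\mathfrak t|+|\mathfrak r|<1$, so (11) is a uniform contraction. It is also a uniform contraction near $-k_0$ when $R\operatorname{Im}k\ge1$.

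Since $k^2-k_0^2\in(1+iB)\mathbb R$, the remaining case is
$$k=-k_0+s(1+iB)/R+O(R^{-2}),\qquad 0\le s\le2/B .$$
We may discard terms that are $o(1)\|(a,b)\|$ as $R\to\infty$. In particular we evaluate $\mathfrak t$ and $\mathfrak r$ at $-k_0$. In the rest of this proof, $c$, $C$ and $O(\cdot)$ refer to absolute constants.

*Transfer matrices.* Put $E(\theta)=\operatorname{diag}(e^{i\theta},e^{-i\theta})$ and $x_j=E(\vartheta/2)(a_j,\ \mathfrak ra_j+\mathfrak tb_j)^{\mathsf T}$. Apart from forcing terms, (11) reads
$$x_{j+1}=E(\Theta_{j+1}-\Theta_j)\begin{pmatrix}1-r_0^2&r_0\\-r_0&1\end{pmatrix}x_j,$$
where
$$\Theta_{4n+l}=-k_0\xi_{4n+l}+(4n+l)\vartheta+(8n+l)s(1+iB).$$
Put $\sigma=s-\gamma/B$, so that $B|\sigma|\le2$. Put also
$$\Theta^{(n)}=n\big(-k_0L+4\vartheta+8s(1+iB)\big)-\tfrac52i\gamma .$$
Modulo $\pi$, condition (9) gives $\Theta^{(n+1)}-\Theta^{(n)}\equiv8\sigma(1+iB)+O(r^2)$. For $n$ outside the exceptional residue class, tuning gives
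$$\Theta_{4n+l}-\Theta^{(n)}\equiv(l-\tfrac52)w_0+l\sigma(1+iB)+O(r).$$
For every $n$ these four differences have bounded imaginary parts.

Let $X_n=E(\Theta^{(n)}-\Theta_{4n+1})x_{4n+1}$. Multiplying four matrices gives
$$X_{n+1}=\pm M_nX_n+\tilde f_n,\qquad M_n=E\big(8\sigma(1+iB)\big)(I+Q_n),$$
with $\|\tilde f\|\le C\|(f,f')\|$ and $|Q_n|\le Cr$. Now $\sum_le^{\pm2i(l-5/2)w_0}=4\cos w_0\cos2w_0$. So (8) gives, for non-exceptional $n$,
$$Q_n=m_0J+O\big(r^2+r|\sigma|\big),\qquad J=\begin{pmatrix}0&i\\-i&0\end{pmatrix}.$$

*An increasing Hermitian form.* Fix a small absolute constant $c_0$.

- If $|\sigma|\le c_0m_0$, let $H=J$. For non-exceptional $n$ we have $M_n^*HM_n-H=2m_0I+O(|\sigma|+r^2)$.
- If $|\sigma|>c_0m_0$, let $H=-\operatorname{sgn}(\sigma)\operatorname{diag}(1,-1)$. The diagonal factor of $M_n$ increases this form by at least $cB|\sigma|$. The term $m_0J$ contributes nothing at first order, because $JH+HJ=0$.

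In both cases (7) gives
$$M_n^*HM_n-H\ \ge\ cB(m_0+|\sigma|)-Cr\,\mathbf 1_{\{n\text{ exceptional}\}}.$$
The increments of $\langle HX_n,X_n\rangle$ sum to zero. Therefore
$$cB(m_0+|\sigma|)\|X\|^2\le Cr\sum_{n\text{ exceptional}}|X_n|^2+C\|\tilde f\|\big(\|X\|+\|\tilde f\|\big).\tag{12}$$

If $B|\sigma|\ge C_1r$ with $C_1$ large, the first term on the right is absorbed by the left side. Otherwise $|M_n|\le1+Cr$, so any product of at most $N$ of the $M_n$ is bounded. Compare each exceptional $X_n$ with each of its $N$ predecessors and average. This gives
$$\sum_{n\text{ exceptional}}|X_n|^2\le CN^{-1}\|X\|^2+CN\|\tilde f\|^2 .$$
The resulting term $Cr^2\|X\|^2$ in (12) is absorbed, since $r^2\ll Bm_0$ by (7). $\square$

*Proof of Proposition 4.* Put $F=(\mathcal A_{\mathbf m}-z)V$. It suffices to prove $\|V\|\le CR\|F\|$ in $L^2$. Indeed, $\mathcal A_{\mathbf m}$ is a uniformly bounded perturbation of the sectorial operator $D\partial_x^2$. This gives (10), and invertibility for large $|z|$. The continuity method then gives invertibility on the whole axis.

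*Step 1: $|z\pm i\nu|\ge\epsilon_1$.* Choose cutoffs $\chi_j$ supported in $[\xi_{j-1},\xi_{j+1}]$, with $\sum\chi_j^2=1$, $\chi_j=1$ on $\{|x-\xi_j|\le R/3\}$, and $|\chi_j'|+|\chi_j''|\le C/R$. The inverses in Lemma 2 are uniformly bounded from $L^2$ to $H^1$ for these $z$. Apply that bound to each $\chi_jV$ and sum the squares. We get $\|V\|_{H^1}\le C\|F\|+CR^{-1}\|V\|_{H^1}$, which suffices.

*Step 2: $0<|z+i\nu|\le\epsilon_1$.* All remaining $z$ follow from this case by conjugation and continuity. Choose $k$ with $\operatorname{Im}k>0$.

Applying $\kappa_j$ to the equation gives $-(1+z)\kappa_j(V)=\kappa_j(F)$, up to overlaps between different pulses. Hence $\|\sum\Pi_jV\|\le C\|F\|+Ce^{-R/2}\|V\|$. Cut the line at the midpoints between pulses into intervals $I_j\ni\xi_j$. Move $\sum\Pi_jV$ and the tails of the potentials to the right side. Then
$$V=G*g,\qquad g=\tilde F-\sum_j\mathbf 1_{I_j}\mathcal V_jV,\qquad\|\tilde F\|\le C\|F\|+Ce^{-R/2}\|V\| .$$
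Define the amplitudes of the waves entering $I_j$ by
$$a_j=\frac1{2ik}\int_{y<I_j}e^{ik(\xi_j-y)}g_1\,dy,\qquad b_j=\frac1{2ik}\int_{y>I_j}e^{ik(y-\xi_j)}g_1\,dy .$$
These are $\ell^2$ sequences. On $I_j$ we have
$$V=\big(a_je^{ik(x-\xi_j)}+b_je^{-ik(x-\xi_j)}\big)e_1+G*(\mathbf 1_{I_j}g)+G_{22}*(\mathbf 1_{I_j^c}g_2)\,e_2 .$$

Use the norm $\|V\|_j=\sup_{I_j}e^{-|x-\xi_j|/2}|V|$. In this norm the last term is at most $C\int_{I_j^c}e^{-|y-\xi_j|/2}|g|\,dy$, and $G*(\mathbf 1_{I_j}\tilde F)$ is at most $CR^{1/2}\|\tilde F\|_{L^2(I_j)}$. Let $V_j^\pm$ be the scattering solutions for the pulse $U_j$. The contraction that defined them gives
$$\Big(\sum_j\|V-a_jV_j^+-b_jV_j^-\|_j^2\Big)^{1/2}\le C\mathcal D+o(1)\|(a,b)\|,\qquad \mathcal D:=R^{1/2}\|F\|+e^{-R/5}\|V\| .$$

Insert this into the identity
$$a_{j+1}=e^{ik\ell_j}a_j+\frac1{2ik}\int_{I_j}e^{ik(\xi_{j+1}-y)}g_1\,dy$$
and its analogue for $b_j$. We obtain (11) with $\|(f,f')\|\le C\mathcal D+o(1)\|(a,b)\|$. By Lemma 5, $\|(a,b)\|\le C\mathcal D$.

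Consequently $\|g\|_{L^2}$ and the $\ell^2$ norm of $\big(\|g\|_{L^1(I_j)}\big)_j$ are at most $C\mathcal D$. On $I_j$ we have
$$|V_1|\le|a_{j-1}|+|b_{j+1}|+C\|g\|_{L^1(I_{j-1}\cup I_j\cup I_{j+1})},$$
and also $\|V_2\|\le C\|g\|$. Thus $\|V\|\le CR^{1/2}\mathcal D$, and so $\|V\|\le CR\|F\|$. $\square$

## 4. Reduction to a lattice of ODEs

Assume that $k_0/\mu$ is irrational, and put $a_*=2^{1+\lambda}\lambda c_1/N_1$. There are arbitrarily large $R$ that satisfy (9) and $a_*e^{-\lambda R}\in i\mathbb R_+$. From now on $R$ is one of these.

The *cluster equations* are, for $l=1,\dots,4$,
$$\dot y_l=\operatorname{Re}\big[i(w_l^+-w_{l-1}^-)\big],\qquad \dot\phi_l=\operatorname{Re}\big[i\zeta(w_l^++w_{l-1}^-)\big],\tag{13}$$
where $w_0^\pm=w_4^\pm=0$ and
$$w_l^\pm=\exp\big(-\lambda(y_{l+1}-y_l)\pm i(\phi_{l+1}-\phi_l)\big),\qquad l=1,2,3 .$$
Let $\mathbf F$ be the vector field on $\ell^\infty$ in which each cluster independently obeys (13). The norm $\|\cdot\|_{\rm Lip}$ is the sup norm plus the Lipschitz constant.

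**Proposition 6.** *For large $R$ there are maps $\mathcal X:\mathfrak M'\to\ell^\infty$ and $\mathcal S:\mathfrak M'\to L^\infty(\mathbb R)$, equivariant under shifts of clusters, such that*
$$\|\mathcal X-\mathbf F\|_{\rm Lip}+\sup\|\mathcal S\|_\infty\le Ce^{-R/2}.$$
*If a solution of $\dot{\mathbf m}=|a_*|e^{-R}\mathcal X(\mathbf m)$ stays in $\mathfrak M$ during a time interval, then $u=\sum U_j+\mathcal S(\mathbf m)$ solves (2) on that interval.*

*For fixed $R$, these conclusions persist for all sufficiently close parameters, with the same $\mathbf F$, $\mathfrak M$ and time scale.*

*Proof. Linear theory.* Let $\mathbf m(t)\in\mathfrak M'$, $t\in\mathbb R$, have Lipschitz constant at most $e^{-R/2}$. Let $H^{1,2}$ be the space of $v$ with $v,v_t,v_{xx}\in L^2(\mathbb R^2)$. It embeds in the bounded continuous functions.

For constant $\mathbf m$, Plancherel's theorem and (10) show that $\partial_t-\mathcal A_{\mathbf m}:H^{1,2}\to L^2$ has an inverse of norm at most $CR$. Patch these inverses with a partition of unity on time intervals of length $R^2$. The result is a left and right inverse of $\partial_t-\mathcal A_{\mathbf m(t)}$, up to errors of norm $CR(R^{-2}+R^2e^{-R/2})$. So this operator also has an inverse of norm at most $CR$.

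Conjugation by the weight
$$\exp\Big(-3R^{-2}\sqrt{1+(t-t_0)^2+(x-x_0)^2}\Big)$$
changes the operator by $O(R^{-2})$, so the bound persists. The weighted space does not depend on $(t_0,x_0)$, and the weight has $L^2$ norm $O(R^2)$. Evaluating the solution at $(t_0,x_0)$ shows that the inverse has norm at most $CR^3$ in each of the norms
$$\|v\|_\infty\qquad\text{and}\qquad\|v\|_*=\sup e^{-|t|/R^2}|v| .$$

*Fixed point.* Let $\chi(\mathbf m)=\max\{0,\,1-(k_0/r)\operatorname{dist}(\mathbf m,\mathfrak M)\}$ and $\kappa(\mathbf m,v)=(\kappa_j(v))_j$. With $u=\sum U_j+v$, consider
$$\dot{\mathbf m}=\chi(\mathbf m)\,\kappa(\mathbf m,v),\qquad v_t=\mathcal A_{\mathbf m}v+\mathcal N(\mathbf m,v),\tag{14}$$
where
$$\mathcal N=D\Lambda\Big(|u|^2u-\sum|U_j|^2U_j\Big)-D\sum\mathcal V_jv .$$
Where $\chi=1$ we have $\partial_t\sum U_j=\sum\Pi_jv$, and so $u$ solves (2).

Put $\eta_0=e^{-0.9R}$. For $\|v\|_\infty\le\eta_0$ we have $|\mathcal N|\le Ce^{-R}$, and $\mathcal N$ is Lipschitz in $(\mathbf m,v)$ with constant $C\eta_0$.

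Take $\mathbf m_0\in\mathfrak M'$ and a continuous $v$ on $\mathbb R^2$ with $\|v\|_\infty\le\eta_0$. Solve the first equation of (14) with $\mathbf m(0)=\mathbf m_0$. The solution stays in $\mathfrak M'=\{\chi>0\}$. Then put $\tilde v=(\partial_t-\mathcal A_{\mathbf m})^{-1}\mathcal N(\mathbf m,v)$. We have $\|\tilde v\|_\infty\le CR^3e^{-R}\le\eta_0$. Differences between two sets of data satisfy
$$\|\Delta\mathbf m\|_*\le2|\Delta\mathbf m_0|+CR^2\|\Delta v\|_*,\qquad\|\Delta\tilde v\|_*\le CR^3\eta_0\big(\|\Delta\mathbf m\|_*+\|\Delta v\|_*\big).$$
So $v\mapsto\tilde v$ is a contraction. Its fixed point satisfies $\|\Delta v\|_*\le CR^3\eta_0|\Delta\mathbf m_0|$.

Define $\mathcal S(\mathbf m_0)=v(0,\cdot)$ and $|a_*|e^{-R}\mathcal X(\mathbf m_0)=\kappa(\mathbf m_0,\mathcal S(\mathbf m_0))$. By uniqueness, $v(t)=\mathcal S(\mathbf m(t))$, and both maps are equivariant.

*The vector field.* Put $\mathcal F(\mathbf m)=\kappa(\mathbf m,\mathcal N(\mathbf m,0))$. Along (14),
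$$\tfrac d{dt}(\kappa-\mathcal F)=-(\kappa-\mathcal F)+\mathcal E(\mathbf m,v).$$
Each term of $\mathcal E$ is either at least quadratic in $v$, or linear in $v$ with a coefficient $O(Re^{-R})$. Hence $|\mathcal E|\le C\eta_0^2$, and $\mathcal E$ has Lipschitz constants $C\eta_0^2$ in $\mathbf m$ and $C\eta_0$ in $v$. At $t=0$ we have $\kappa-\mathcal F=\int_{-\infty}^0e^t\mathcal E\,dt$. As a function of $\mathbf m_0$, this has Lipschitz norm at most $CR^3\eta_0^2\le e^{-3R/2}$.

It remains to compute $\mathcal F_j$ up to $O(e^{-3R/2})$ in $C^1$. To this accuracy only the terms $D\mathcal V_j(U_{j+1}+U_{j-1})$ of $\mathcal N(\mathbf m,0)$ contribute. In the frame of pulse $j$ we may replace $U_{j+1}$ by its tail $we^{\lambda x}$, where $w=2^\lambda e^{-\lambda\ell_j+i(\phi_{j+1}-\phi_j)}$. Green's formula gives
$$\operatorname{Re}\int\psi_i\,\mathcal V(we^{\lambda x})=\operatorname{Re}\int\psi_i\,\mathcal L_0(we^{\lambda x})=\operatorname{Re}(2\lambda c_iw).$$
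The left neighbour is treated by parity. Interactions between different clusters are $O(e^{-5R})$. By the choice of $R$, we get $\mathcal F=|a_*|e^{-R}\mathbf F+O(e^{-3R/2})$.

*Persistence.* The operator $\mathcal A_{\mathbf m}:H^2\to L^2$ depends continuously on the parameters, uniformly in $\mathbf m$. So (10) persists, with $2C$ in place of $C$. All other estimates above are locally uniform in the parameters, and the leading term of $\mathcal F$ is continuous in them. $\square$

## 5. Controlling one cluster

This section concerns only the ODE (13). Take $\delta>0$ small, with $\log(1/\delta)\in(2\pi/\mu)\mathbb N$, and measure $y_3,y_4$ from $\log(1/\delta)$. The middle bond $w_2^\pm$ then acquires a factor $\delta$.

### The heteroclinic grid

For $\delta=0$, the pulses $(1,2)$ and $(3,4)$ form independent pairs, called I and II. For a pair, let $\rho,\Phi$ be the differences of positions and phases (right minus left), and let $p,\Psi$ be their means. With $W=e^{-\lambda\rho}\cos\Phi$,
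$$\begin{aligned}\dot\rho&=-2e^{-\rho}\sin(\mu\rho)\cos\Phi,&\qquad\dot\Phi&=2\operatorname{Re}(\zeta e^{-\lambda\rho})\sin\Phi,\\ \dot p&=-e^{-\rho}\cos(\mu\rho)\sin\Phi,&\dot\Psi&=-\operatorname{Im}(\zeta W).\end{aligned}$$
This is the familiar two-pulse system; see [TVZ].

Call a point with $\rho=h\pi/\mu$, $h\in\mathbb Z$, and $\Phi\in\pi\mathbb Z$ a *corner of level $h$*. There $W=\pm e^{-h\pi/\mu}$ is real, and the pair rotates with frequency $\Omega=-\zeta_2W$. The linearization in $(\rho,\Phi)$ is $\operatorname{diag}(-2\mu W,\,2\zeta_1W)$. Since $\zeta_1>0$, every corner is a saddle.

The segments joining neighbouring corners are heteroclinic orbits, which we call *edges*. Each edge reverses the sign of $W$.

- From a corner with $W>0$ there are two edges $\Phi\to\Phi\pm\pi$. On them $\dot p=-\dot\Phi/(2\zeta_1)$, so $p$ changes by $\mp d/2$, where $d=\pi/\zeta_1$.
- From a corner with $W<0$ there are two edges $h\to h\pm1$. On them $p$ is constant.

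### Melnikov coefficients

Suppose pair I runs along an edge from $W_-$ to $W_+$, while pair II rests at a corner with value $W'$ and frequency $\Omega'$. The case with the roles exchanged reduces to this one by the symmetry $(y_l,\phi_l)\mapsto(-y_{5-l},\phi_{5-l})$.

The linearized equation for the coordinate normal to the edge is scalar. Write it as $\dot w=-(\dot\eta/\eta)w$. The function $\eta>0$ decays exponentially at both ends. The middle bond adds $\operatorname{Re}(iw_2^+)$ or $\operatorname{Re}(i\zeta w_2^+)$ to the normal equation. So the relevant Melnikov coefficient is
$$\mathcal J=\int_{\mathbb R}\eta(t)\,e^{\lambda y_2(t)-i\phi_2(t)+i\Omega't}\,dt .$$

**Lemma 7.** *For each small $\mu$ there is $h_0\ge1$ such that, for all but countably many $k_0$, the following holds. If the level of the resting pair differs by at least $h_0$ from the levels on the edge, then $\mathcal J\ne0$.*

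*Proof.* There are countably many cases. For fixed $\mu$, each $\mathcal J$ is analytic in $k_0\in(0,\infty)$ through $\zeta=\zeta^0/k_0^2$. It suffices to show that none vanishes identically.

*An edge $\Phi=\Phi_-\pm\theta$, $0<\theta<\pi$.* Put $\sigma=1/\zeta_1$, $b=\zeta_2/(2\zeta_1)$ and $b'=bW'/W_-$. The numbers $b,b'$ are nonzero and independent of $k_0$. Up to irrelevant constants,
$$\dot\theta=2\zeta_1W_-\sin\theta,\quad\eta=(\sin\theta)^{\mu\sigma},\quad y_2=\mp\sigma\theta/2,\quad\phi_2=-b\log\sin\theta\pm\theta/2 .$$
So $\mathcal J$ is a nonzero multiple of
$$\int_0^\pi(\sin\theta)^{\mu\sigma-1+ib}\big(\tan\tfrac\theta2\big)^{-ib'}e^{\mp(\lambda\sigma+i)\theta/2}\,d\theta .$$
This is holomorphic in $\operatorname{Re}\sigma>0$. As $\mu\sigma\to i(b'-b)$, the end $\theta=0$ produces a pole. The contribution of the end $\theta=\pi$ stays bounded, because its exponent tends to $-1+2ib'\ne-1$. So the integral is not identically zero.

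*An edge from $\rho_-$ to $\rho_+=\rho_-\pm\pi/\mu$.* The function $\rho(t)$ does not depend on $k_0$. Put $s=k_0^{-2}$. Up to a nonzero factor,
$$\mathcal J=\int e^{\lambda\rho(t)/2}e^{-s\Gamma(t)}dt,\qquad\dot\Gamma=2\operatorname{Re}(\zeta^0W)+i\operatorname{Im}\big(\zeta^0(W'-W)\big).$$
As $t\to\pm\infty$, $\dot\Gamma$ converges exponentially to
$$\Gamma_\pm=2W_\pm\operatorname{Re}\zeta^0+i(W'-W_\pm)\operatorname{Im}\zeta^0,\qquad \operatorname{Re}\Gamma_-<0<\operatorname{Re}\Gamma_+ .$$
Therefore
$$\lim_{s\downarrow0}s\mathcal J=\frac{e^{\lambda\rho_+/2}}{\Gamma_+}-\frac{e^{\lambda\rho_-/2}}{\Gamma_-}.$$
This can vanish only if $|\Gamma_+/\Gamma_-|=e^{(\rho_+-\rho_-)/2}$. But $|\Gamma_+/\Gamma_-|$ tends to $e^{-(\rho_+-\rho_-)}$ as $W'/W_-\to0$, and to $1$ as $|W'/W_-|\to\infty$. So the limit is nonzero when $h_0$ is large. $\square$

### Moves

Assume the conclusion of Lemma 7. Fix levels $h_{\rm I},h_{\rm II}$ with $|h_{\rm I}-h_{\rm II}|>h_0$. We use only corners of levels $h_{\rm I},h_{\rm I}+1$ for pair I and $h_{\rm II},h_{\rm II}+1$ for pair II. In a *move*, either one pair runs along an edge while the other rests, or both pairs rest.

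Collect the variables $(\rho,\Phi)$ of both pairs in $z\in\mathbb R^4$, and the variables $(p,\Psi)$ in $x\in\mathbb R^4$. Then (13) has the form
$$\dot z=f(z)+\delta f_1(z,x),\qquad\dot x=g(z)+\delta g_1(z,x).$$
Let $z_\circ$ be a point where both pairs are at corners. Split $z-z_\circ=(u,s)\in\mathbb R^2\times\mathbb R^2$ into unstable and stable coordinates, and put
$$\hat x=(\hat p,\hat\Psi)=x-g'(z_\circ)f'(z_\circ)^{-1}(z-z_\circ),\qquad q=(s,\hat x).$$
Thus $(u,q)$ are affine coordinates attached to $z_\circ$. The equation for $\hat x$ has no term linear in $z-z_\circ$ when $\delta=0$.

Put $T=\log^2\delta$. Write $X\lesssim X'$ if $|X|\le T^CX'$ for some $C$ independent of $\delta$. Note that $e^{-cT}$ is smaller than every power of $\delta$.

**Lemma 8.** *Fix $P$, and let $\delta$ be small. For every move $z_-\to z_+$ and every $\hat x_0$ with $|\hat p_0|\le P$, there are $C^1$ maps $G(q,u')$ and $H(q,u')$, defined for*
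$$|s|\le2\delta T,\qquad|\hat x-\hat x_0|\le\delta,\qquad|u'|\le\delta T,$$
*with the following properties. The orbit that starts at $(G,q)$ in the coordinates of $z_-$ is, at time $T$, at $(u',H)$ in the coordinates of $z_+$. Moreover:*

1. *$|G|+|H_s|\le C\delta$, where $H_s$ is the $s$-component of $H$;*
2. *$\partial_q(G,H)\lesssim1$ and $\partial_{u'}(G,H)\lesssim\delta$;*
3. *the orbit stays at distance $\lesssim\delta$ from an orbit of the $\delta=0$ system that performs the move. In particular, $\hat p$ changes by the displacement of the move, with error $\lesssim\delta$.*

*Proof.* We use Lin's method [Li]. Let $z^*(t)$ be the edge and $\mathbf n$ its unit normal in the plane of the moving pair. For $\tau\in[T/3,2T/3]$, write $z=z^*(t-\tau)+w$. Add an artificial force $\Delta\,\eta(t-\tau)\mathbf n$, with $\Delta\in\mathbb R$ unknown.

*The linear problem.* Consider
$$\dot w=f'(z^*(t-\tau))w+\Delta\,\eta(t-\tau)\mathbf n+F(t).$$
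Prescribe the stable part $s$ of $w(0)$ and the unstable part $u'$ of $w(T)$. Require the component tangent to the edge to vanish at $t=\tau$.

The system is triangular. The normal component $w_\perp$ is prescribed at both ends, which forces
$$\Delta\int_0^T\eta(t-\tau)^2dt=\big[\eta(t-\tau)w_\perp\big]_0^T-\int_0^T\eta(t-\tau)F_\perp\,dt.\tag{15}$$
Integrate the normal component from the ends towards $\tau$, and the tangent component from $\tau$ outwards. The resting pair gives a constant saddle. Every integration runs in a decaying direction, so
$$|w(t)|\le C\int_0^Te^{-c|t-t'|}|F(t')|\,dt'+Ce^{-ct}|s|+Ce^{-c(T-t)}|u'|.\tag{16}$$
The number $|\Delta|$ obeys the same bound with $t=\tau$.

The off-diagonal coefficient of the system is $O(e^{-c|t-\tau|})$. So $s$ enters the unstable part of $w(0)$, and $u'$ enters the stable part of $w(T)$, only with a factor exponentially small in $T$.

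*The nonlinear problem.* Now $F=O(|w|^2)+\delta f_1(z,x)$. Here $x$ is obtained by integrating its equation from $t=0$, with the given initial $\hat x$. On a ball $\|w\|_\infty\le C\delta T$ the resulting map has Lipschitz constant $\lesssim\delta$. So it has a unique fixed point, which depends smoothly on $(\tau,q,u')$. Since $|F|\le C\delta$, statements 1 and 3 hold for it.

Differentiating the fixed point equation gives $\partial_sw=O(1)$ and $\partial_{\hat x}w,\ \partial_\tau w\lesssim\delta$. Then (15) gives $\partial_q\Delta\lesssim\delta$ and
$$\Delta=\delta\operatorname{Re}\big(C_*(\hat x)\,e^{i(\Omega'-\Omega_-)\tau}\big)+\mathcal R,\qquad \mathcal R,\ \partial_\tau\mathcal R\lesssim\delta^2.\tag{17}$$
The exponential appears because delaying the transition by $\tau$ changes the relative phase of the pairs by $(\Omega'-\Omega_-)\tau$. The coefficient $C_*$ is $\mathcal J$ times a factor whose modulus is bounded above and below for $|\hat p|\le P+1$. Also $\Omega'\ne\Omega_-$, since the levels differ.

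*Dependence on $u'$.* Both (16) and integration from $0$ are bounded in the norm $\sup e^{c(T-t)/2}|\cdot|$. So, at fixed $\tau$,
$$|\partial_{u'}(w,x)(t)|\le Ce^{-c(T-t)/2},\qquad|\partial_{u'}\Delta|\le Ce^{-cT/6}.$$
It follows, as for statement 1, that $\partial_{u'}G$ and $\partial_{u'}H_s$ are $\lesssim\delta$.

On $[3T/4,T]$ we have $|z-z_+|\le C\delta T$. In the coordinates of $z_+$,
$$|\partial_{u'}\dot{\hat x}|\le C(|z-z_+|+\delta)\,|\partial_{u'}(w,x)| .$$
Integrating over this interval gives $\partial_{u'}\hat x(T)\lesssim\delta$.

*Removing the force.* Choose a zero, near $T/2$, of the leading term of (17) at $\hat x_0$. It continues to a zero $\tau(q,u')$ of $\Delta$ at which $|\partial_\tau\Delta|\ge c\delta$. Hence $\partial_q\tau\lesssim1$ and $\partial_{u'}\tau\lesssim\delta$. Since $\partial_\tau(G,H)\lesssim1$, substituting this $\tau$ gives a true orbit and proves statement 2.

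When both pairs rest, the same argument applies without $\tau$ and $\Delta$. $\square$

## 6. Proof of the theorem

Call a parameter in $\mathcal P$ *good* if

- $\mathfrak r(-k_0)\ne0$;
- $k_0/\mu$ and $k_0/\zeta_1=k_0^3/\operatorname{Re}\zeta^0$ are irrational;
- the conclusion of Lemma 7 holds.

By Lemmas 3 and 7 and Fubini's theorem, almost every parameter is good. Fix a good one. We choose the remaining constants in this order: first the levels and $P$, then $\delta$, then $Y$, and last $R$ and $L$.

### Tuning by loops

Since $k_0/\mu$ is irrational, we can choose levels with $|h_{\rm I}-h_{\rm II}|>h_0$ and
$$\|k_0h_{\rm I}\pi/\mu-(\theta_2-\theta_1)\|_\pi\le r/4,\qquad\|k_0h_{\rm II}\pi/\mu-(\theta_4-\theta_3)\|_\pi\le r/4 .$$
A pair is *at home* if it is at a corner of its chosen level with $W>0$. Suppose both pairs are at home. Then the cluster is tuned, with a margin $r/2$, provided $k_0p_{\rm I}$ and $k_0p_{\rm II}$ are within $r/4$ of two specific target values mod $\pi$.

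A *loop* consists of four edges, starting at home:
$$\Phi\to\Phi\pm\pi,\qquad h\to h+1,\qquad\Phi\to\Phi\pm\pi,\qquad h+1\to h .$$
It returns the pair home. Depending on the signs, it changes $p$ by $0$, $d$ or $-d$.

The number $k_0d/\pi$ is irrational. So there is $n_0$, independent of the targets, such that every progression $p+d\mathbb Z$ contains a point $p'\in[0,n_0d]$ with $k_0p'$ within $r/4$ of the target. If $p\in[-1,n_0d+1]$, then $p'$ is reached in at most $n_0+1$ loops.

Put $P=(n_0+3)d$ and $n_1=4+8(n_0+1)$. Choose $\delta$ so small that Lemma 8 applies, and that the errors of $Nn_1$ consecutive moves add up to much less than $r/k_0$. Choose $Y$ to exceed by $1$ all $|y_l|$ that occur in these moves, including the shift $\log(1/\delta)$.

### Simultaneous moves in the coupled lattice

We work in the time of (13). Cut off $\mathbf F$ smoothly, cluster by cluster, outside $\{|y_j|\le Y+1\}$. Extend each component of $\mathcal X-\mathbf F$ from $\mathfrak M$ to $\ell^\infty$ by McShane's formula, followed by truncation. This preserves the Lipschitz norm and the equivariance.

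Let $\mathbf f^T$ be the time-$T$ map of $\mathbf F$. By variation of constants, the time-$T$ map of $\mathcal X$ is $\mathbf f^T\circ(\mathrm{id}+e)$, where $\|e\|_{\rm Lip}\to0$ as $R\to\infty$.

We follow discs of unstable directions, as in the theory of blenders [BD]. Assign a pair of corners to every cluster and use the corresponding coordinates $(u_n,q_n)$. A *disc* is a graph
$$\{(u,\Gamma(u)):\|u\|_\infty\le\delta T\},\qquad\operatorname{Lip}\Gamma\le\delta^{1/2},$$
on which all $|s_n|\le\delta T$. On a disc, each $q_n$ varies by at most $2\delta^{3/2}T\ll\delta$.

**Claim.** *Let $R$ be large. Take a disc on which all $|\hat p_n|\le P$, and choose a move for each cluster. Then the time-$T$ image of the disc contains a disc at the new corners. The orbits ending on it satisfy statement 3 of Lemma 8 in every cluster.*

To prove this, apply Lemma 8 in each cluster, with $\hat x_0$ taken from $\Gamma(0)$. Write $G,H$ for the product maps. Given $\|u'\|_\infty\le\delta T$, solve
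$$u=G\big(\Gamma(u)+e_q,\,u'\big)-e_u,\qquad(e_u,e_q)=e(u,\Gamma(u)).$$
By statements 1 and 2, the right side maps the ball $\|u\|_\infty\le\delta T$ into itself, with Lipschitz constant $\lesssim\delta^{1/2}$. The solution $u(u')$ has Lipschitz constant $\lesssim\delta$. Put $\Gamma'(u')=H(\Gamma(u)+e_q,u')$. Then $\operatorname{Lip}\Gamma'\lesssim\delta$, and the $s$-components of $\Gamma'$ are at most $C\delta$. So the graph of $\Gamma'$ is a disc. The orbits ending on it differ from those of Lemma 8 by $o(1)$ as $R\to\infty$. This proves the claim.

### Taking turns

A *round* consists of $N$ *slots*, numbered $0,\dots,N-1$. Each slot consists of $n_1$ moves. During slot $i$ the clusters with $n\equiv i\pmod N$ are active, and all others rest.

Let $\omega\in\{0,1\}^{\mathbb Z^2}$ and $j_0\in\mathbb N$. Start at the beginning of round $-j_0$ with a constant graph $\Gamma$ that is the same in all clusters. Take all pairs at home, with $s=0$ and with $\hat p\in[0,n_0d]$ on target. In round $j$, an active cluster does the following.

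1. If its index is $nN$ and $\omega(j,n)=1$, pair I makes a loop with zero displacement. Otherwise the cluster rests for four moves.
2. Pair I, and then pair II, makes at most $n_0+1$ loops to reach a point of $[0,n_0d]$ that is on target. The loops are chosen from the current value of $\hat p$ at the centre of the disc.
3. The cluster rests until its next slot.

Each cluster is re-aimed from its actual position once per round, so errors do not accumulate. By induction, the Claim applies at every step, $|\hat p_n|\le P$ throughout, and every inactive cluster is tuned.

Stop after round $j_0$. Take the point $u=0$ of the last disc and follow it backwards through the discs. This orbit lies in $\mathfrak M$ at all times, so the cutoff and the extension do not affect it. By Proposition 6 it gives a solution of (2), with modulus at most $2$, on the corresponding time interval.

### Reading the bits

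Consider the end of the second move of round $j$. At that time, pair I of cluster $nN$ is near level $h_{\rm I}+\omega(j,n)$.

For $b=0,1$, let $K_b\subset C([0,NL])$ consist of the functions that, on $[0,L]$, are within $1/8$ of some
$$\sum_{l=1}^4\operatorname{sech}(x-lR-y_l),\qquad|y_l|\le Y,\quad|y_2-y_1-(h_{\rm I}+b)\pi/\mu|\le1 .$$
These sets are closed. Since $\pi/\mu$ and $R$ are large, their distance is at least $1/2$. At the reading time of round $j$, the modulus of our solution on $[nNL,(n+1)NL]$, translated to $[0,NL]$, lies in $K_{\omega(j,n)}$.

Let $j_0\to\infty$. By interior parabolic estimates, a subsequence of these solutions converges locally uniformly to a bounded solution on $\mathbb R^2$. The limit has the same readings. Shift time and undo the scaling of §2. This proves (a).

### Circles

The allowed values of $L$ contain an interval, and all estimates are uniform in $L$. So every large length, in the units of (2), can be written as $n_*NL$ with $n_*\in\mathbb N$ and $L$ allowed.

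Take $\omega$ periodic in $n$ with period $n_*$, and use the same rule in all clusters to choose the loops. Every step of the construction is equivariant, so the solutions are $n_*NL$-periodic in $x$. They are bounded for all time, so they lie in the global attractor of the periodic problem. Over $j$ rounds they give $2^{n_*j}$ orbits that are pairwise separated by a fixed distance. The entropy is therefore at least $n_*\log2/T_0$. This proves (b).

### Openness

Once $R$ is fixed, the PDE enters this section only through Proposition 6, which persists for nearby parameters. So (a) and (b) hold on a neighbourhood of every good parameter. The union of these neighbourhoods is open and has full measure in $\mathcal P$. $\blacksquare$
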